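# The Cubic Price of Adaptive Corruption and the Optimal Sample Size for Dense Constraint Satisfaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** An adaptive adversary corrupts a sample after seeing it, while an oblivious adversary corrupts the source in advance. We determine the order of the worst-case gap between the two. Suppose that a statistical task can be solved with $n$ samples against the oblivious adversary, and that each letter can be corrupted in at most $d$ ways. Then $O(n^3\min\{d\log d,\ \log^2 d\,\log^2 n\})$ samples suffice against the adaptive adversary. This improves the bound $O(n^4\log^2 d)$ of Blanc and Valiant. The exponent 3 is optimal: for erasures, where $d=2$, we give a testing problem on which every algorithm needs $\Omega(n^3)$ samples. The upper bound follows from a mismatch estimate in terms of a Yatracos-type distance between the source and its empirical distribution. The same estimate shows that the value of a dense constraint satisfaction problem, such as Max-Cut, can be found to within $\epsilon$ from $O(\epsilon^{-2})$ random variables of the instance. This order is optimal and improves on $O(\epsilon^{-4})$.

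**Keywords:** Adaptive adversaries, minimum-distance estimation, mismatch, property testing, Rademacher averages, robust statistics.

## I. Introduction

In his work on joint universal lossy coding and identification, Raginsky [1] controlled the performance of a code designed from data by a restricted distance between the source and its empirical distribution. His argument builds on Yatracos [2] and on Devroye and Lugosi [3], and it rests on two observations:

1. The loss from designing a code for the wrong source is bounded by a distance between sources. The empirical distribution may be far from the source in variation. However, only the tests that compare two candidates matter, and these are few enough to obey a uniform law of large numbers.
2. If the code for each block is chosen from what precedes that block, then choosing a code is decoupled from using it. The loss can then be accounted for one block at a time.

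Our argument resembles his in outline, but concerns two questions outside source coding.

The first comes from robust statistics. Blanc, Lange, Malik and Tan [4] asked whether an adversary gains much by seeing the sample before corrupting it. Canonne, Hopkins, Li, Liu and Narayanan [5] found a polynomial, though at most quadratic, gap between the two sample complexities in Gaussian mean testing. Blanc and Valiant [6] then proved a general equivalence. If an algorithm uses $n$ samples and tolerates the oblivious adversary, one may run it on a random subsample of $O(n^4\epsilon^{-4}\log^2 d)$ adaptively corrupted letters, and its failure probability rises by at most $\epsilon$. Here $d$ is the number of ways to corrupt a letter. This left the true exponent undetermined. We show that it equals 3, and we reduce $\epsilon^{-4}$ to $\epsilon^{-2}$, up to logarithmic factors when $d$ is large.

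The second comes from property testing. Goldreich, Goldwasser and Ron [7] showed that the maximum cut of a dense graph can be estimated from a sample whose size depends only on the accuracy $\epsilon$. Alon, Fernandez de la Vega, Kannan and Karpinski [8] obtained sample size $O(\epsilon^{-4}\log(1/\epsilon))$ for dense constraint satisfaction problems. The logarithm was removed by Rudelson and Vershynin [9] for arity two, and by Mathieu and Schudy [10] for every fixed arity. We know of no better upper bound. The elementary lower bound is $\Omega(\epsilon^{-2})$, and we show that it is attained.

Both questions ask how much an optimizer gains by facing the empirical distribution instead of the source. This is a mismatch problem, but it differs from the one in [1] in two ways.

First, the optimizer may use any rule whatever, so no uniform law holds over the rules. We therefore form the Yatracos class from comparisons between the *actions available at one letter*. Each action is scored by its average payoff against the other $n-1$ letters of a block. Such a score is an average of functions specified by only $n-1$ actions, which keeps the class small. Tests built from best responses also appear in hypothesis selection [11], [12].

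Second, the step that resembles forward adaptation takes place inside the proof. We replace the sample by the source in many small portions, and choose the rule for each portion from the mixture formed so far. This step is close to the hybrid analysis of the greedy algorithm in [10] and to the Frank–Wolfe method [13].

Section II fixes the definitions. Section III contains the mismatch theorem and the matching bounds for adversaries. Section IV compares our method with earlier ones and extends it to source identification on infinite alphabets. Section V treats constraint satisfaction and replacement noise, and Section VI lists what remains open. Appendix A recalls standard inequalities, and Appendices B and C prove two propositions.

## II. Preliminaries

The alphabet $\mathcal X$ is finite or countable, and no bound below depends on its size. Logarithms are to base 2. The letter $C$ denotes an absolute constant that may change from line to line. We write $[d]=\{1,\dots,d\}$ and $P\varphi=\int\varphi\,dP$, and $d_V$ is the variational distance. Given $X_1,\dots,X_m$ drawn i.i.d. from $P$, their empirical distribution is $P_m$.

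**Definition 1 (block problem).** Let $n\ge1$, $d\ge2$ and $\mathcal W=\mathcal X\times[d]$. We call the second coordinate of $(x,a)\in\mathcal W$ an *action*. A block problem consists of a payoff $f:\mathcal W^n\to[0,1]$ and a cost $c:\mathcal W\to[0,\infty)$ with $c(x,1)=0$ for all $x$.

Let $\mathcal C(P)$ be the set of distributions $\nu$ on $\mathcal W$ that have $\mathcal X$-marginal $P$ and satisfy $\nu c\le1$. Put

$$U(\nu)=\int f\,d\nu^{n},\qquad V(P)=\sup_{\nu\in\mathcal C(P)}U(\nu).$$

Thus $V(P)$ is the best payoff of a memoryless randomized rule that meets the budget on the source $P$. The set $\mathcal C(P)$ is nonempty and convex. Averaging $f$ over permutations of its arguments does not change $U$, so we assume that $f$ is symmetric.

Adversaries are modeled as in [4], [6].

**Definition 2 (adversaries).** A *corruption model of degree $d$* is a map $\rho:\mathcal X\times\mathcal X\to[0,\infty]$ such that, for every $x$, $\rho(x,x)=0$ and $\rho(x,y)<\infty$ for at most $d$ letters $y$.

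- The *oblivious* adversary chooses a joint law of $(X,Y)$ with $X\sim P$ and $\mathbb E\rho(X,Y)\le1$. The algorithm receives i.i.d. copies of $Y$.
- The *adaptive* adversary sees $X_1,\dots,X_m$ and chooses $Y_1,\dots,Y_m$ with $m^{-1}\sum_i\rho(X_i,Y_i)\le1$. The algorithm receives $Y_1,\dots,Y_m$.

For example, *$\eta$-erasure* has a special letter $\bot$ with $\rho(x,\bot)=1/\eta$ for $x\ne\bot$, and forbids all other changes. Its degree is 2. In *$\eta$-replacement* every change costs $1/\eta$, and the degree is $|\mathcal X|$.

**Definition 3 (task).** A *task* is a family of sources, together with a set of acceptable outputs for each source. An algorithm solves the task with error $\delta$ against a given kind of adversary if, for every source in the family and every adversary of that kind, its output is acceptable with probability at least $1-\delta$.

## III. Mismatch and the price of adaptivity

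For a distribution $\nu$ on $\mathcal W$, define the score

$$g_\nu(w)=\int f(w,w_2,\dots,w_n)\,d\nu^{n-1}(w_2,\dots,w_n).$$

For $g:\mathcal W\to[0,1]$ and $\lambda\ge0$, define

$$\varphi_{g,\lambda}(x)=\max_{a\in[d]}\big[g(x,a)-\lambda c(x,a)\big].$$

Since action 1 is free, $0\le\varphi_{g,\lambda}\le1$.

The functions $\varphi_{g_\nu,\lambda}$ will serve as our Yatracos class. For an integer $L\ge1$, let $\Lambda_L=\{k2^{-L}:k=1,\dots,2^L\}$ and

$$\Delta_L(P,Q)=\sup_{\nu,\lambda}\big|Q\varphi_{g_\nu,\lambda}-P\varphi_{g_\nu,\lambda}\big|.$$

The supremum is over $\lambda\in\Lambda_L$ and over all $\nu$ whose $\mathcal X$-marginal is $(1-s)Q+sP$ for some $s\in[0,1]$.

We need two propositions. The first is a deterministic mismatch estimate, proved in Appendix B.

**Proposition 1.** *For all sources $P,Q$ and all $L\ge1$,*

$$|V(Q)-V(P)|\le n\big(\Delta_L(P,Q)+2^{-L}\big).$$

The second takes the place of the Vapnik–Chervonenkis inequality, and is proved in Appendix C.

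**Proposition 2.** *Let $\omega$ be a discrete random variable and let $M\ge2$. For each value of $\omega$, let $G_{\omega,1},\dots,G_{\omega,M}$ be functions from $\mathcal W$ to $[0,1]$. Let $\mathcal H$ consist of all functions $\mathbb E\,G_{\omega,\ell}$, where $\ell\in[M]$ is any random index jointly distributed with $\omega$. Then, for any $x_1,\dots,x_m\in\mathcal X$ and independent uniform signs $\xi_i$,*

$$\mathbb E\sup_{g\in\mathcal H,\ \lambda\in\Lambda_L}\frac1m\sum_{i=1}^m\xi_i\varphi_{g,\lambda}(x_i)\le C\min\left\{\sqrt{\frac{d\log M}{m}},\ \ 2^{-L}+L\sqrt{\frac{\log d\,\log M}{m}}\right\}.$$

**Theorem 1.** *For every block problem, every source $P$, and all integers $m,L\ge1$,*

$$\mathbb E|V(P_m)-V(P)|\le C\sqrt{\frac{n^3d\log d}{m}},\tag{1}$$

$$\mathbb E|V(P_m)-V(P)|\le Cn\left(2^{-L}+L\log d\,\sqrt{\frac nm}\right).\tag{2}$$

*Moreover, for $t>0$,*

$$\Pr\{|V(P_m)-\mathbb EV(P_m)|>t\}\le2e^{-2mt^2/n^2}.\tag{3}$$

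*Proof.* By Proposition 1, it suffices to bound $\mathbb E\Delta_L(P,P_m)$. The class that defines this distance depends on the sample. We first enlarge it so that symmetrization applies.

Let $X_1',\dots,X_m'$ be a second, independent sample, with empirical distribution $P_m'$. Regard both samples as fixed. Let

$$\omega=\big((J_2,Z_2),\dots,(J_n,Z_n)\big),$$

where all components are independent, each $J_k$ is uniform on $[m]$, and $Z_k\sim P$.

An *index* $\ell$ specifies, for each $k=2,\dots,n$, one of the three letters $X_{J_k},X'_{J_k},Z_k$ and one of the $d$ actions. It thereby determines points $w_2,\dots,w_n\in\mathcal W$, and we set

$$G_{\omega,\ell}(w)=f(w,w_2,\dots,w_n).$$

Add one further index for which $G_{\omega,\ell}\equiv0$. The number of indices is $M=(3d)^{n-1}+1$, so $\log M\le3n\log d$. Let $\mathcal H$ be the class of Proposition 2, and put

$$\mathcal F=\{\varphi_{g,\lambda}:g\in\mathcal H,\ \lambda\in\Lambda_L\}.$$

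This class has three properties.

(a) It contains every function in the definition of $\Delta_L(P,P_m)$. Indeed, suppose that $\nu$ has marginal $(1-s)P_m+sP$. Independently for each $k$, select $Z_k$ with probability $s$ and $X_{J_k}$ otherwise. Then draw the action from the conditional law under $\nu$, given the selected letter. The points $w_2,\dots,w_n$ are i.i.d. with law $\nu$, so $g_\nu\in\mathcal H$.

(b) It is unchanged if $X_i$ and $X_i'$ are exchanged for any $i$. For each $\omega$, such an exchange only permutes the indices.

(c) It contains the zero function.

The functions defining $\Delta_L(P,P_m)$ do not depend on the second sample. Hence Jensen's inequality and (a) give

$$\mathbb E\Delta_L(P,P_m)\le\mathbb E\sup_{\varphi\in\mathcal F}|P_m\varphi-P_m'\varphi|.$$

By (c), the supremum of the absolute value is at most the sum of the two one-sided suprema. By (b), each of these has expectation

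$$\mathbb E\sup_{\varphi\in\mathcal F}\frac1m\sum_{i=1}^m\xi_i\big(\varphi(X_i)-\varphi(X_i')\big).$$

Condition on both samples and split this supremum into two. Proposition 2 applies to each part, so $\mathbb E\Delta_L(P,P_m)$ is at most four times the bound given there. Combining this with Proposition 1 and $\log M\le 3n\log d$ proves (2). It also proves (1), on letting $L\to\infty$.

For (3), suppose that one letter of the sample is changed. Any $\nu\in\mathcal C(P_m)$ assigns a distribution of actions to each of the $m$ positions. Keep these distributions at the unchanged positions, and use action 1 at the changed one. The new rule is feasible for the new sample and is within variational distance $1/m$ of $\nu$. Its payoff therefore differs by at most $n/m$. So $V(P_m)$ has bounded differences $n/m$, and Lemma A.3 applies. ∎

For $0<\epsilon\le1$, write

$$\kappa(n,d,\epsilon)=\min\{d\log d,\ \log^2d\,\log^2(2n/\epsilon)\}.$$

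Use (1), or (2) with $L$ of order $\log(2n/\epsilon)$. This gives

$$m\ge C\,\frac{n^3\,\kappa(n,d,\epsilon)}{\epsilon^2}\quad\Longrightarrow\quad\mathbb E|V(P_m)-V(P)|\le\epsilon.\tag{4}$$

**Theorem 2.** *Fix a corruption model of degree $d\ge2$. Suppose that an algorithm $A$ solves a task with $n$ samples and error $\delta$ against the oblivious adversary. Let $m$ satisfy the condition in (4). Run $A$ on $n$ letters drawn uniformly, with replacement, from a corrupted sample of size $m$. This solves the task with error at most $\delta+\epsilon$ against the adaptive adversary.*

*Proof.* Fix a source $P$ of the task. List the letters reachable from $x$ at finite cost as $y(x,1)=x,\ y(x,2),\dots,y(x,d)$, with repetitions if necessary. Put $c(x,a)=\rho(x,y(x,a))$. Let $f(w_1,\dots,w_n)$ be the probability that $A$, on input $y(w_1),\dots,y(w_n)$, gives an output that is unacceptable for $P$.

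Every $\nu\in\mathcal C(P)$ describes an oblivious adversary, so $V(P)\le\delta$.

An adaptive adversary chooses actions $a_1,\dots,a_m$. The empirical distribution $\nu$ of the pairs $(X_i,a_i)$ then lies in $\mathcal C(P_m)$. Given the sample and these actions, the failure probability is $U(\nu)\le V(P_m)$. Take expectations and apply (4). ∎

The next theorem shows that no other reduction has a smaller exponent.

**Theorem 3.** *Let $0<\eta<1/2$. For every sufficiently large even $n$, there is a binary testing task on at most $n$ letters with the following properties under $\eta$-erasure.*

1. *It can be solved with $n$ samples and error $0.02$ against the oblivious adversary.*
2. *For every $m\le10^{-6}\eta^2n^3$, every algorithm that uses $m$ samples has error at least $0.49$ against the adaptive adversary.*

*Proof.* Put

$$N=\lfloor\eta n/20\rfloor,\qquad\gamma=10/n,\qquad\theta=2(\eta+\gamma).$$

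The alphabet consists of $0$, $\bot$, and $N$ *pairs* of letters $(j,+),(j,-)$. Every source gives mass $1-\theta$ to $0$. The source $P_0$ spreads the remaining mass uniformly over the $2N$ paired letters. For $\sigma\in\{+,-\}^N$, the source $P_\sigma$ spreads it uniformly over the $N$ letters $(j,\sigma_j)$. The task is to decide whether the source is $P_0$ or one of the $P_\sigma$.

*The oblivious adversary.* Say that a string has a *conflict* if it contains both letters of some pair. The test answers $P_0$ exactly when there is a conflict. Erasures cannot create a conflict, so the test never errs on $P_\sigma$.

Under $P_0$, let $u_j,v_j$ be the masses left on the two letters of pair $j$. Both are at most $b=\theta/(2N)$, and

$$\sum_j(u_j+v_j-b)\ge\theta-\eta-\theta/2=\gamma.$$

Consider the pairs with $u_j+v_j>b$. In each of them, the heavier letter has mass at least $b/2$, and the lighter has mass at least $u_j+v_j-b$. So the lighter letters of these pairs have total mass at least $\gamma$. Look for one of them in the first half of the sample, and for its partner in the second half. This gives

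$$\Pr\{\text{conflict}\}\ge\big(1-e^{-n\gamma/2}\big)\big(1-e^{-n\theta/(8N)}\big).\tag{5}$$

The right side is at least $(1-e^{-5})^2>0.98$, which proves the first assertion.

*The cost of removing all conflicts.* In a sample of size $m$ from $P_0$, let $A_j,B_j$ count the two letters of pair $j$. Put $K=\sum_j\min(A_j,B_j)$ and $\mu=\theta m/N$.

The difference $D=A_j-B_j$ satisfies $\mathbb ED^2=\mu$ and $\mathbb ED^4\le\mu+3\mu^2$. By Hölder's inequality,

$$\mathbb E|D|\ge\frac{(\mathbb ED^2)^{3/2}}{(\mathbb ED^4)^{1/2}}\ge\frac12\min(\mu,\sqrt\mu).$$

Changing one letter changes $K$ by at most 1. Using $\min(A_j,B_j)=(A_j+B_j-|D|)/2$ and Lemma A.3, we obtain

$$\mathbb EK\le\frac{\theta m}2-\frac14\min\big(\theta m,\sqrt{N\theta m}\big),\qquad\operatorname{Var}K\le\frac m2.\tag{6}$$

For large $n$ we have $\gamma\le\theta/8$, and also

$$\frac{N\theta}{64\gamma^2}\ge\frac{\eta^2n^3}{128000}\ge m.$$

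Thus $\gamma m\le\frac18\min(\theta m,\sqrt{N\theta m})$. Since $\theta m/2=\eta m+\gamma m$, Chebyshev's inequality yields

$$\Pr\{K>\eta m\}\le32\max\left\{\frac1{\theta^2m},\frac1{N\theta}\right\}.$$

For large $n$, this is at most $0.01$ whenever $m\ge3200/\theta^2$. For smaller $m$, a union bound gives $\Pr\{K>0\}\le m^2Nb^2$, which is also at most $0.01$ for large $n$.

*The adaptive adversary.* Under $P_0$, let $\tau_j$ be the more frequent sign in pair $j$, with ties broken by a fair coin. Mark the letters of pair $j$ that have the other sign. There are $K$ marked letters in all. The adversary erases them if $K\le\eta m$, and otherwise does nothing.

Call the *pattern* the record of which positions hold $0$, which pair each other position belongs to, and which positions are marked. Reversing all signs in one pair preserves the law of the sample. Hence $\tau$ is uniform and independent of the pattern.

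Now let the source be $P_\sigma$, with $\sigma$ uniform. The adversary privately redraws every sign by a fair coin. This produces an auxiliary sample from $P_0$ that is independent of $\sigma$. It then erases the positions that the first adversary would erase in the auxiliary sample.

The pattern has the same law as before. The surviving letters carry the signs $\sigma$, which are uniform and independent of the pattern. The two experiments can therefore be coupled so that the observed strings agree whenever $K\le\eta m$. Their variational distance is at most $0.01$, so the two error probabilities of any test sum to at least $0.99$. ∎

**Remark 1.** For $d=2$, the bound (1) is sharp in $n$ and $m$ simultaneously. Let $n$ be large and even, and let $m\ge n^3$. In the construction above take

$$\theta=1,\qquad N=\lfloor n/40\rfloor,\qquad\gamma=\tfrac18\sqrt{N/m},\qquad\eta=\tfrac12-\gamma.$$

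Let the two actions be keeping and erasing a letter, and let $f$ indicate that there is no conflict. Since $n\gamma\le1$, (5) gives $V(P_0)\le1-n\gamma/4$.

By (6), $\mathbb EK\le\eta m-\gamma m$. The inequality $(z-h)_+\le z^2/(4h)$ then gives $\mathbb E(K-\eta m)_+\le1/(8\gamma)$. Erasing each marked letter with probability $\min(1,\eta m/K)$ shows that

$$\mathbb EV(P_m)\ge1-\frac{n}{8\gamma m}=1-\frac{8n\gamma}{N}.$$

For $N\ge64$, it follows that $\mathbb EV(P_m)-V(P_0)\ge n\gamma/8\ge C^{-1}\sqrt{n^3/m}$.

**Remark 2.** As in [6], the two adversaries have exactly the same budget. Theorem 3 depends on this, since the adaptive adversary saves only a fraction of order $1/n$ of its budget. The theorem says nothing about comparisons in which the oblivious adversary is given a larger budget.

## IV. Comparisons and extensions

### A. Comparison with correlation rounding

Blanc and Valiant [6] condition on enough corrupted letters to make the next $n$ letters nearly independent. They then repair the distortion of the source caused by this conditioning. Each of the two steps costs a factor of order $n^2\epsilon^{-2}\log d$.

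Our proof never makes the letters independent. For fixed $d$, a score involves $n-1$ actions, so the Yatracos distance is of order $\sqrt{n/m}$. The payoff has degree $n$, which contributes one more factor of $n$. Remark 1 shows that both factors are real. The algorithm itself, random subsampling, is that of [4], [6].

### B. Comparison with exhaustive sampling

The classical arguments for dense problems approximate the scores using about $\epsilon^{-2}$ sampled variables. They then take a union bound, at accuracy $\epsilon$, over all assignments to these variables. This leads to $\epsilon^{-4}$.

The first bound in Proposition 2 avoids approximating the scores. A contraction inequality removes the maximum over actions, after which averaging costs nothing. Rudelson and Vershynin [9] used contraction in a related way to obtain sharp bounds for the cut norm of a random submatrix. Proposition 1 lets us apply it directly to the optimum, with no cut decomposition.

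### C. Extension to identification on infinite alphabets

Replacement noise on an infinite alphabet has infinite degree, so Theorem 2 does not cover it. In general, some dependence on the degree is necessary [6]. For additive noise, adaptivity can even destroy the learnability of a class of distributions [14].

For source identification under replacement noise, a minimum-distance estimate removes the dependence on the alphabet, at the price of two factors of 2. The last step below is the usual robustness argument for such estimates [15].

**Corollary 1.** *Let $\mathcal Q$ be any class of sources. Suppose that an estimator $A$, given $n$ samples from any $P$ with $d_V(P,Q)\le2\eta$ and $Q\in\mathcal Q$, is within variational distance $\alpha$ of $Q$ with probability at least $2/3$. If $m\ge C(n^3+n^2\log(2/\delta))$, then some estimator identifies every $Q\in\mathcal Q$ to within $2\alpha$, with probability at least $1-\delta$, from $m$ samples under adaptive $\eta$-replacement.*

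*Proof.* Fix a letter $x_0$. Consider the block problem with two actions: keep the letter at no cost, or turn it into $x_0$ at cost $1/(2\eta)$. For $Q\in\mathcal Q$, let the payoff be the probability that $A$ errs by more than $\alpha$ from $Q$. Denote the value of this problem by $V_Q$. By hypothesis, $V_Q(Q)\le1/3$.

Let $T_Q\subseteq\mathcal X^m$ be the set of strings whose empirical distribution has $V_Q$-value less than $1/2$. By (1) and (3), a sample $S$ from $Q$ lies in $T_Q$ with probability at least $1-\delta$.

Given the corrupted string, choose $\widehat Q\in\mathcal Q$ to minimize its Hamming distance to $T_{\widehat Q}$. If $S\in T_Q$, this minimum is at most $\eta m$. So some $S'\in T_{\widehat Q}$ differs from $S$ in at most $2\eta m$ positions.

Write $x_0$ in those positions. Both strings become the same string $S''$, and both changes respect the budget. On a random subsample of $S''$, the output of $A$ is within $\alpha$ of $Q$ with probability greater than $1/2$. The same holds for $\widehat Q$. These two events intersect, so $d_V(Q,\widehat Q)\le2\alpha$. ∎

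## V. Examples

### A. Dense constraint satisfaction

An instance of arity $r$ has variables $1,\dots,N$ with values in $[q]$, $q\ge2$. It also has a payoff $f:([N]\times[q])^r\to[0,1]$ that vanishes whenever a variable is repeated. Its value is

$$\mathrm{OPT}=\max_{\sigma:[N]\to[q]}\ \frac1{N^r}\sum_{x_1,\dots,x_r}f\big((x_1,\sigma(x_1)),\dots,(x_r,\sigma(x_r))\big).$$

For Max-Cut, $r=q=2$, and $f$ indicates an edge whose endpoints receive different values.

Draw $m$ variables uniformly with replacement. Let $\mathrm{OPT}_m$ be the value of the induced instance, with variables counted by multiplicity and the sum normalized by $m^r$.

**Theorem 4.** *If $m\ge C\epsilon^{-2}\big(r^3\kappa(r,q,\epsilon)+r^2\log(2/\delta)\big)$, then $|\mathrm{OPT}_m-\mathrm{OPT}|\le\epsilon$ with probability at least $1-\delta$.*

*In particular, for fixed $r,q,\delta$, a sample of $O(\epsilon^{-2})$ variables suffices. Already for Max-Cut with $\delta=1/3$, every estimator that sees only the induced instance needs $\Omega(\epsilon^{-2})$ variables.*

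*Proof.* Take the block problem with $n=r$, $d=q$ and $c\equiv0$, and let $P$ be uniform on $[N]$. Since $f$ vanishes on tuples with a repeated variable, $U(\nu)$ is affine in each conditional distribution $\nu(\cdot\mid x)$ separately. Its supremum is therefore attained by a deterministic assignment. Hence $V(P)=\mathrm{OPT}$ and $V(P_m)=\mathrm{OPT}_m$. The upper bound follows from (3) and (4).

For the lower bound, label the vertices independently as left, right or isolated, with probabilities $p/2$, $p/2$ and $1-p$. Join every left vertex to every right vertex. As $N\to\infty$, $\mathrm{OPT}\to p^2/2$ in probability, and the induced instance reveals no more than $m$ independent labels.

An $\epsilon$-accurate estimate distinguishes $p=1/2$ from $p=1/2+10\epsilon$. For small $\epsilon$, the two label distributions have relative entropy $O(\epsilon^2)$. Pinsker's inequality gives $m=\Omega(\epsilon^{-2})$. ∎

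### B. Replacement noise

For $\eta$-replacement on a finite alphabet, Theorem 2 shows that subsampling from $O(n^3\log^2|\mathcal X|\log^2n)$ letters suffices at constant $\epsilon$.

The exponent is optimal for subsampling in this model too. Take the source $P_0$ of Theorem 3. Any $P$ with $d_V(P,P_0)\le\eta$ dominates $\min(P,P_0)$, which is obtained from $P_0$ by removing mass at most $\eta$. So (5) still holds, and every oblivious adversary leaves a conflict with probability at least $0.98$.

For $m\le10^{-6}\eta^2n^3$, on the other hand, an adaptive adversary can turn all marked letters into $0$ with probability at least $0.99$. No subsample then contains a conflict.

## VI. Summary and discussion

We have bounded the gain from optimizing against a sample, rather than against its source, by a Yatracos-type distance. With a fixed number of actions and blocks of length $n$, the gain is $O(\sqrt{n^3/m})$, and this order is attained. Two consequences follow. The worst-case cost of an adaptive adversary of bounded degree is exactly cubic in the oblivious sample size. The sample size for dense constraint satisfaction of fixed arity and alphabet is exactly of order $\epsilon^{-2}$.

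Several questions remain. We have not determined the best dependence on the degree $d$, nor whether the factor $\log^2(2n/\epsilon)$ is needed when $d$ is large. For replacement noise, our cubic lower bound concerns subsampling and not all algorithms. Finally, the example of Remark 1 uses a budget and the one in Theorem 3 is a testing problem. They do not show that the cubic dependence is necessary in Theorem 4 or in Corollary 1.

## Appendix A. Standard inequalities

Lemmas A.1 and A.3 can be found in [16]. Lemma A.2 is due to Maurer [17].

**Lemma A.1 (maxima).** *If $N\ge2$ and $\mathbb Ee^{tZ_k}\le e^{s^2t^2/2}$ for all real $t$ and all $k\in[N]$, then $\mathbb E\max_kZ_k^2\le Cs^2\log N$.*

By Hoeffding's lemma, the hypothesis holds for $\sum_i\xi_iv_i$ with $s=\|v\|_2$. It also holds, with $s^2=1/r$, for the centered average of $r$ independent $[0,1]$-valued variables.

**Lemma A.2 (vector contraction).** *Let $T\subset(\mathbb R^d)^m$ be bounded, and let $h:\mathbb R^d\to\mathbb R$ be 1-Lipschitz in the Euclidean norm. For independent uniform signs $\xi_i$ and $\xi_{ia}$,*

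$$\mathbb E\sup_{t\in T}\sum_i\xi_ih(t_i)\le\sqrt2\,\mathbb E\sup_{t\in T}\sum_{i,a}\xi_{ia}t_{ia}.$$

**Lemma A.3 (bounded differences).** *Let $F$ be a function of $m$ independent variables that changes by at most $b$ when one of them is changed. Then $\operatorname{Var}F\le mb^2/2$ and $\Pr\{|F-\mathbb EF|>t\}\le2e^{-2t^2/(mb^2)}$.*

## Appendix B. Proof of Proposition 1

Write $\Gamma=\Delta_L(P,Q)+2^{-L}$. For $g:\mathcal W\to[0,1]$, let

$$T(P,g)=\sup_{\nu\in\mathcal C(P)}\nu g.$$

We first compare these linear problems for $P$ and $Q$. The use of duality to do so is familiar from distributionally robust learning [18].

We claim that

$$T(P,g)=\min_{0\le\lambda\le1}\big(\lambda+P\varphi_{g,\lambda}\big).\tag{B.1}$$

For $\nu\in\mathcal C(P)$ and $\lambda\ge0$, we have $\nu g\le\lambda+\nu(g-\lambda c)\le\lambda+P\varphi_{g,\lambda}$. This proves one inequality.

For the other, let $v(b)$ be the supremum of $\nu g$ over all $\nu$ with marginal $P$ and $\nu c\le b$. The function $v:[0,\infty)\to[0,1]$ is concave and nondecreasing. It therefore has a supergradient $\lambda$ at $b=1$, and $0\le\lambda\le v(1)-v(0)\le1$. Every $\nu$ with marginal $P$ and finite cost then satisfies

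$$\nu g-\lambda\,\nu c\le v(1)-\lambda.$$

Apply this to the rule that takes a maximizing action on a finite set of letters, and action 1 elsewhere. Letting that set increase to $\mathcal X$ gives $P\varphi_{g,\lambda}\le v(1)-\lambda$. This proves (B.1).

Now let $g=g_\nu$, where the marginal of $\nu$ is a mixture of $P$ and $Q$. Let $\lambda$ attain the minimum in (B.1), and choose $\lambda'\in\Lambda_L$ with $\lambda\le\lambda'\le\lambda+2^{-L}$. Since $\varphi_{g,\lambda}$ is nonincreasing in $\lambda$,

$$T(Q,g)\le\lambda'+Q\varphi_{g,\lambda'}\le\lambda+P\varphi_{g,\lambda}+\Gamma=T(P,g)+\Gamma.\tag{B.2}$$

Next we convert a rule for $Q$ into a rule for $P$. Fix $\nu_0\in\mathcal C(Q)$ and an integer $k$. For $j=0,\dots,k-1$, choose $\mu_j\in\mathcal C(P)$ with

$$\mu_jg_{\nu_j}\ge T(P,g_{\nu_j})-1/k,$$

and put $\nu_{j+1}=\nu_j+(\mu_j-\nu_0)/k$. Then

$$\nu_j=\Big(1-\frac jk\Big)\nu_0+\frac1k\sum_{i<j}\mu_i.$$

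So $\nu_j$ is a probability distribution whose marginal is a mixture of $Q$ and $P$, and (B.2) applies to $g_{\nu_j}$. By convexity, $\nu_k\in\mathcal C(P)$.

The signed measure $\nu_{j+1}-\nu_j$ has total variation norm at most $2/k$. Expand the product measure $\nu_{j+1}^n$ and use the symmetry of $f$ to obtain

$$U(\nu_{j+1})-U(\nu_j)\ge\frac nk\big(\mu_jg_{\nu_j}-\nu_0g_{\nu_j}\big)-\left[\Big(1+\frac2k\Big)^n-1-\frac{2n}k\right].$$

For fixed $n$, the term in square brackets is $O(k^{-2})$. Since $\nu_0g_{\nu_j}\le T(Q,g_{\nu_j})$, (B.2) shows that the term in parentheses is at least $-\Gamma-1/k$. Summing over $j$ gives

$$V(P)\ge U(\nu_k)\ge U(\nu_0)-n\Gamma-O(1/k).$$

Let $k\to\infty$ and take the supremum over $\nu_0$. We obtain $V(Q)-V(P)\le n\Gamma$. The distance $\Delta_L$ is symmetric in $P$ and $Q$, so the reverse inequality holds as well. ∎

## Appendix C. Proof of Proposition 2

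Let $R$ be the expectation to be bounded.

*First bound.* Replacing $\lambda c$ by $\min(\lambda c,1)$ does not change $\varphi_{g,\lambda}$, because $0\le g\le1$ and action 1 is free. The maximum of $d$ coordinates is 1-Lipschitz. Lemma A.2 and the symmetry of the signs therefore give

$$\frac{mR}{\sqrt2}\le\mathbb E\sup_{g\in\mathcal H}\sum_{i,a}\xi_{ia}g(x_i,a)+\mathbb E\sup_{\lambda\ge0}\sum_{i,a}\xi_{ia}\min\big(\lambda c(x_i,a),1\big).$$

Every $g\in\mathcal H$ is an average of the functions $G_{\omega,\ell}$, and the law of $\omega$ is the same for all $g$. By Lemma A.1, the first term is at most

$$\mathbb E_\omega\mathbb E_\xi\max_{\ell\in[M]}\sum_{i,a}\xi_{ia}G_{\omega,\ell}(x_i,a)\le C\sqrt{md\log M}.$$

For the second term, order the $md$ pairs $(i,a)$ by decreasing cost. For every $\lambda$, the coefficients then form a nonincreasing sequence in $[0,1]$. Such a sequence is a convex combination of indicators of initial segments. The second term is thus at most the expected maximum absolute partial sum of $md$ signs. By Doob's inequality, this is at most $2\sqrt{md}$. Hence $R\le C\sqrt{d\log M/m}$.

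*Second bound.* We combine Maurey's sampling argument [19] with chaining.

For each sign vector $\xi$, choose a pair $(g,\lambda)$ that comes within $2^{-L}$ of the supremum. Choose also a joint law of $(\omega,\ell)$ that represents $g$. Given $\xi$, draw $(\omega_1,\ell_1),(\omega_2,\ell_2),\dots$ independently from this law. The conditional law of the sequence $(\omega_t)$ does not depend on $\xi$, so this sequence is independent of $\xi$.

For $j=0,\dots,L$, put

$$r_j=4^j\lceil\log d\rceil,\qquad g_j=\frac1{r_j}\sum_{t=1}^{r_j}G_{\omega_t,\ell_t}.$$

Define vectors in $[0,1]^m$ by

$$u=\big(\varphi_{g,\lambda}(x_i)\big)_i,\qquad u_j=\big(\varphi_{g_j,\lambda}(x_i)\big)_i,\qquad u_{-1}=0.$$

Apply Lemma A.1 conditionally on $\xi$. For each $i$,

$$\mathbb E\max_a|g_j(x_i,a)-g(x_i,a)|^2\le\frac{C\log d}{r_j}\le C4^{-j}.$$

Consequently,

$$\mathbb E\|u-u_j\|_2^2\le Cm4^{-j},\qquad\mathbb E\|u_j-u_{j-1}\|_2^2\le Cm4^{-j}.\tag{C.1}$$

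Given $(\omega_t)$, the vector $u_j-u_{j-1}$ is determined by $\lambda$ and $\ell_1,\dots,\ell_{r_j}$. It therefore belongs to a set of at most $2^LM^{r_j}$ vectors, and this set does not depend on $\xi$. Let $Z_j$ be the maximum of $|\langle\xi,v\rangle|/\|v\|_2$ over its nonzero members, with $Z_j=0$ if there are none. Lemma A.1 gives

$$\mathbb EZ_j^2\le C(L+r_j\log M).$$

By the Cauchy–Schwarz inequality and (C.1),

$$\mathbb E\langle\xi,u_j-u_{j-1}\rangle\le\mathbb E\big[Z_j\|u_j-u_{j-1}\|_2\big]\le C\sqrt m\left(2^{-j}\sqrt L+\sqrt{\log d\,\log M}\right).$$

Also, $\mathbb E\langle\xi,u-u_L\rangle\le\sqrt m\,\mathbb E\|u-u_L\|_2\le Cm2^{-L}$. Adding these bounds over $j=0,\dots,L$ and dividing by $m$ gives

$$R\le2^{-L}+\frac1m\mathbb E\langle\xi,u\rangle\le C\left(2^{-L}+L\sqrt{\frac{\log d\,\log M}{m}}\right).\qquad∎$$
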